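\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
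\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\PGL}{PGL}

\title[Linear growth on quartic del Pezzo surfaces]{Linear growth for rational points on quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G35 (11G50, 11H06, 14G05)}

\begin{document}

\begin{abstract}
Every quartic del Pezzo surface over $\QQ$ is shown to have $O(B^{1+\ve})$ rational points of height at most $B$ away from its lines. The result is unconditional and no conic is required. When the Picard rank $\rho$ is at least $2$, the bound is sharpened to $O(B(\log B)^{\rho-1})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset\PP^4$ be a quartic del Pezzo surface over $\QQ$, that is, a smooth complete intersection of two quadrics. Write $\rho$ for its Picard rank over $\QQ$, $U$ for the complement of its $16$ lines and $H$ for the usual height, and put
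\[
N(B)=\#\{x\in U(\QQ):H(x)\leq B\}.
\]
According to Manin's conjecture \cite{BM,FMT}, we should have $N(B)\sim cB(\log B)^{\rho-1}$ with $c>0$ whenever $X(\QQ)\neq\emptyset$. A weaker form, the linear growth conjecture, asks for $N(B)=O(B^{1+\ve})$.

Upper bounds of this strength have so far depended on a conic bundle structure. If $X$ contains a conic defined over $\QQ$, linear growth is due to Salberger (see Browning and Swarbrick Jones \cite{BSJ}). La Bret\`eche and Browning \cite{BB} proved the asymptotic formula for one such surface. Browning and Sofos \cite[Thm.~1.1]{BS}, building on Frei, Loughran and Sofos \cite{FLS}, showed that
\begin{equation}\label{eq:BS}
N(B)\asymp B(\log B)^{\rho-1}
\end{equation}
for every $X$ with a rational point and a conic over $\QQ$. A general surface has $\rho=1$ and contains no such conic. For these, the best unconditional estimate known to us is Salberger's $O(B^{3/2+\ve})$, from \cite{Sal}. Glas and Hochfilzer \cite{GH} reach $O(B^{5/4+\ve})$ by assuming a hypothesis on the ranks of elliptic curves. We prove linear growth in all cases.

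\begin{theorem}\label{t:main}
Let $X$ be any quartic del Pezzo surface over $\QQ$. Then
\[
N(B)=O_{X,\ve}(B^{1+\ve})
\]
for every $\ve>0$.
\end{theorem}

The upper bound in \eqref{eq:BS} also extends without loss to all surfaces with $\rho\geq2$, including those without a conic.

\begin{theorem}\label{t:two}
Let $X$ be a quartic del Pezzo surface over $\QQ$ with $\rho\geq2$. Then $N(B)=O_X(B(\log B)^{\rho-1})$ for $B\geq2$.
\end{theorem}

Most of the paper concerns the case $\rho=1$. Blowing up a rational point produces a conic bundle, and hence a maximal order $\cO$ in a quaternion algebra over $\QQ(t)$. Each rational point of $X$ gives a left ideal of $\cO$, and the point can be recovered from the class of this ideal. In \S\ref{s:one} we choose a representative of the class whose norm is a polynomial of large degree $k$, with coefficients of size only $Y=B^{1/(2k-1)}$. We can then afford to lose a factor $Y^{o(k)}$ when counting ideals.

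The ideals are counted in \S\ref{s:count} by arranging them in two ways. Those in a given class correspond to points of a lattice, and shrinking the region in this lattice replaces them by ideals of smaller norm. Those with a given irreducible norm correspond to points on a conic over a number field, and Poisson summation replaces them by ideals of smaller covolume. Neither operation gives a bound by itself, but alternating them does. Theorem \ref{t:two} is proved in \S\ref{s:two} by an independent spacing argument.

Several ingredients have well-known antecedents. The relation between intersections of quadrics and modules over Clifford algebras is developed by Kuznetsov \cite{Kuz}. Our change of representative is a form of linkage in the sense of Peskine and Szpiro \cite{PS}. The Poisson step is a crude version of the functional equation of the Eisenstein series in \cite{FMT}, and local densities are treated as in Weil \cite{Weil}. The use of complementary conic classes in \S\ref{s:two} goes back to Salberger's argument for conic bundles.

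\begin{remark}
For $\rho=1$ we fall short of the conjectured bound $O(B)$, and we prove no asymptotic formula. The ranges in which our two operations are efficient do not quite meet. Crossing the gap costs a power of $Y$, which becomes $B^\ve$ only on letting $k$ grow.
\end{remark}

We assume throughout that $X(\QQ)\neq\emptyset$. Implied constants may depend on $X$, on $\ve$ and on $k$. The letter $A$ denotes a positive constant which may change from line to line but depends \emph{only on $X$}. Its independence of $k$ is essential.

\section{Preliminary results}

\subsection{Geometry of numbers}

Let $E$ be a finite-dimensional vector space over $\QQ$, and give $E_\Ad$ the Haar measure for which $E_\Ad/E$ has volume $1$. A \emph{body} is a product $T=\prod_vT_v\subset E_\Ad$, where the $T_p$ are the completions of a lattice in $E$ and $T_\infty$ is a symmetric convex body. We write $\#T$ for the number of points of $E$ in $T$, and $\lambda T$ for the result of dilating $T_\infty$ by $\lambda$. Let $T^*$ be the polar body for a non-degenerate pairing on $E$, and let $L\subset E$ be a subspace. Standard results on convex bodies and successive minima \cite[Ch.~VIII]{Cas} give
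\begin{gather}
\#T\gg\vol T,\qquad \#(\lambda T)\ll\lambda^{\dim E}\#T\quad(\lambda\geq1),\label{eq:G1}\\
\vol T\cdot\vol T^*\asymp1,\qquad \#T\asymp\vol T\cdot\#T^*,\label{eq:G2}\\
\vol T\asymp\vol(T\cap L_\Ad)\cdot\vol(T\bmod L_\Ad),\label{eq:G3}
\end{gather}
with constants depending only on $\dim E$. The last relation holds place by place, with equality at the finite places.

We write $T\preceq T'$ if there is a positive integer $a=O(1)$ such that $aT_p\subset T_p'$ for all $p$ and $T_\infty\subset aT'_\infty$. This implies $\#T\ll\#T'$ and $\vol T\ll\vol T'$. Two bodies are \emph{comparable} if $T\preceq T'\preceq T$.

If $E=\QQ^n$, let $\det L$ be the covolume of $L(\ZZ)=L\cap\ZZ^n$. The unit ball meets $L_\Ad$ in a body of volume $\asymp1/\det L$, and its image modulo $L_\Ad$ has volume $\asymp\det L$. Schmidt's inequality \cite[Ch.~I, \S8]{Sch} states that
\begin{equation}\label{eq:G4}
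\iota\cdot\det(L\cap L')\det(L+L')\leq\det L\cdot\det L',
\end{equation}
where $\iota$ is the index of $L(\ZZ)+L'(\ZZ)$ in $(L+L')(\ZZ)$.

\subsection{Gauss sums and Hankel matrices}

For a matrix $M$ over $\QQ_v$, let $\cH(M)$ be the maximum of $1$ and the absolute values of all its minors. This is multiplicative on block diagonal matrices. By the Cauchy--Binet formula, $\cH(P^TMP)\ll\cH(M)$ if $P$ has bounded entries.

Let $\phi$ be the characteristic function of $\ZZ_p^n$, or the standard Gaussian if $v=\infty$, and let $e_v$ be the standard character. For symmetric $M$ we have, uniformly in $v$,
\begin{equation}\label{eq:gauss}
\int_{\QQ_v^n}\phi(x)e_v(x^TMx)\,dx\ll\cH(M)^{-1/2}.
\end{equation}
Indeed, for $v=\infty$ the modulus of the integral is $\det(1+4M^2)^{-1/4}$. For $v=p$ its square is at most the measure of $\{x\in\ZZ_p^n:2Mx\in\ZZ_p^n\}$, which is $\cH(2M)^{-1}$.

\begin{lemma}\label{l:hankel}
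Let $l\leq n\leq2l-1$ and $\eta>0$. Let $M(z)=(z_{r+s})_{0\leq r,s<l}$, where $z=(z_0,\dots,z_{n-1})$ and $z_n,\dots,z_{2l-2}$ are arbitrary linear forms in $z$. Then
\[
\int_{\QQ_v^n}\cH(M(z))^{-2-\eta}\,dz\ll_{l,\eta}1,
\]
uniformly in $v$ and in the linear forms.
\end{lemma}

\begin{proof}
For $r=2s+e<n$ with $e\in\{0,1\}$, let $D_r$ be the minor with rows $0,\dots,s$ and columns $e,\dots,e+s$. Put $D_{-1}=D_{-2}=1$. Then $D_r-D_{r-2}z_r$ is a polynomial in $z_0,\dots,z_{r-1}$. For $0<\gamma<1$ and $T\geq1$ it follows that
\[
\int_{|z_r|\leq T}|D_r|^{-\gamma}\,dz_r\ll_\gamma T^{1-\gamma}|D_{r-2}|^{-\gamma},
\]
uniformly in $v$. Integrating over $z_{n-1},\dots,z_0$ in turn, we see that the set $\cH(M(z))\leq T$ has measure at most
\[
T^{2\gamma}\int_{\|z\|\leq T}|D_{n-1}D_{n-2}|^{-\gamma}\,dz\ll T^{2\gamma+n(1-\gamma)}.
\]
Take $\gamma$ close to $1$ and sum over dyadic $T$.
\end{proof}

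\section{Surfaces of Picard rank one}\label{s:one}

In this section and the next we assume that $\rho=1$. Our goal here is to reduce Theorem \ref{t:main} for such surfaces to a count of ideals.

\subsection{A quaternion order}

Fix $x_0\in X(\QQ)$. It lies on no line, since the one or two lines through it would give a Galois invariant class with self-intersection $-1$ or $0$. Hence the blow-up $S$ of $X$ at $x_0$ is a smooth cubic surface of Picard rank $2$.

Choose coordinates with $x_0=(0:0:0:0:1)$ in which $X$ is given by $zy_3=Q_1(y)$ and $zy_4=Q_2(y)$, for quadratic forms in $y=(y_1,\dots,y_4)$. Then $S$ has equation $y_4Q_1=y_3Q_2$, and the exceptional line is $y_3=y_4=0$. The map $\pi=y_4/y_3$ is a conic bundle on $S$, whose fibre above $t$ is
\[
(Q_2-tQ_1)(y_1,y_2,y_3,ty_3)=\sum_{1\leq i,l\leq3}q_{il}(t)y_iy_l=0.
\]
After scaling, the symmetric matrix $(q_{il})$ has entries in $\ZZ[t]$. We have $\deg q_{il}\leq w_i+w_l$, where $(w_1,w_2,w_3)=(\frac12,\frac12,\frac32)$.

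There are five singular geometric fibres. None of the singular fibres is split over its residue field, because $S$ has Picard rank $2$ (see \cite[\S2]{FLS}). By Serre \cite{Serre}, almost all fibres of a conic bundle with a non-split fibre have no rational point. We may therefore choose $y_3,y_4$ so that the fibre at infinity is smooth and has no rational point. Then $f=\det(q_{il})$ is a separable quintic.

Let $H_S$ be the height on $S\subset\PP^3$. The class $-K_X$ pulls back to $-2K_S$ minus a fibre, so
\begin{equation}\label{eq:heights}
H(x)\asymp H_S(x)^2/H(\pi(x)).
\end{equation}

Consider the Clifford algebra over $\QQ[t]$ with generators $e_1,e_2,e_3$ and relations $e_ie_l+e_le_i=2q_{il}$. Its even part $\cO$ has basis
\[
(\beta_0,\dots,\beta_3)=(1,e_1e_2,e_1e_3,e_2e_3),
\]
to which we give degrees $(d_0,\dots,d_3)=(0,1,2,2)$. Put $\deg\sum x_i\beta_i=\max(\deg x_i+d_i)$. The space $\cO_n$ of elements of degree at most $n$ has dimension $4n-1$ for $n\geq1$. We use the coordinates given by the elements $t^r\beta_i$. These define integrality, the maximum norms $\|\cdot\|_v$, and the unit ball $\cB_n$, which is a body in $\cO_n$.

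Write $\alpha\mapsto\bar\alpha$ for conjugation and $\nr\alpha=\alpha\bar\alpha$. For elements of bounded degree and $h\in\QQ_v[t]$ we have
\begin{equation}\label{eq:norms}
\|\alpha\alpha'\|_v\ll\|\alpha\|_v\|\alpha'\|_v,\qquad
\|\bar\alpha\|_v\asymp\|\alpha\|_v,\qquad
\|h\alpha\|_v\asymp\|h\|_v\|\alpha\|_v.
\end{equation}
The constants are $1$ at finite places, the last relation being Gauss's lemma.

For $\alpha\in\cO_n$, the coefficient of $t^{2n}$ in $\nr\alpha$ is a quadratic form in the top coefficients of $\alpha$. It is the norm form of the quaternion algebra attached to the fibre at infinity, which is anisotropic. Hence
\[
\deg\nr\alpha=2\deg\alpha,\qquad\deg(\alpha\alpha')=\deg\alpha+\deg\alpha'.
\]
In particular $\cO\otimes\QQ(t)$ is a division algebra.

If $h$ is irreducible and $h\nmid f$, then $\cO/h\cO$ is a quaternion algebra over $\QQ[t]/(h)$. If $h\mid f$, then over the completion at $h$ the form $(q_{il})$ is equivalent to $\langle a,b,ch\rangle$, where $a,b,c$ are units and $-ab$ is not a square modulo $h$. The completion of $\cO$ is then the valuation ring of a division algebra. Thus $\cO$ is a maximal $\QQ[t]$-order.

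By an \emph{ideal} we mean a non-zero left ideal $I$ of $\cO$. Ideals are locally principal \cite{Reiner}. We take the reduced norm $g=\nr I$ to be a primitive polynomial in $\ZZ[t]$, determined up to sign. Then $g\in I$ and $I\bar I=g\cO$, and the characteristic polynomial of $t$ on $\cO/I$ is proportional to $g^2$. Put $I_n=I\cap\cO_n$ and
\[
\deg I=\deg g,\qquad Y(I)=\|g\|_\infty,\qquad W(I)=\det I_{\deg I+1}.
\]
For $Y,W\geq1$, let $\cN(Y,W)$ be the number of ideals with $\deg I\leq k$, $Y(I)\leq Y$ and $W(I)\leq W$. The following result is proved in \S\ref{s:count}.

\begin{proposition}\label{p:ideals}
For every $k\geq1$ and $\ve>0$ we have $\cN(Y,W)\ll Y^{Ak^{2/3}}W^{1+\ve}$.
\end{proposition}

\subsection{Covolumes of ideals}\label{s:cov}

Let $g\in\ZZ[t]$ be primitive of degree $j$, where $1\leq j\leq k$. For each place $v$ choose $r_v\in\{0,\dots,k\}$ maximising $|g(r_v)|_v$. By interpolation $|g(r_v)|_v\asymp\|g\|_v$, with equality at primes $p>k$. The element $\xi_v=(t-r_v)^{-1}$ of $\QQ[t]/(g)$ is a root of a monic polynomial of degree $j$ whose coefficients are $v$-adically bounded, and are integral if $v=p>k$. Put
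\[
R_v=\{P(\xi_v):P\in\QQ_v[t],\ \deg P<j,\ \|P\|_v\leq1\},\qquad
\cA_v=\bigoplus_{i=0}^3R_v\xi_v^{d_i}\beta_i.
\]
Then $\cA=\prod_v\cA_v$ is a body in $\cO/g\cO$.

Multiplication by $\xi_v^n$ turns a polynomial of degree at most $n$ in $t$ into one of degree at most $n$ in $\xi_v$, with comparable norm. Hence, for bounded $n\geq j+1$,
\begin{equation}\label{eq:ball}
\text{the image of }\prod_v\xi_v^n\cB_{n,v}\text{ is comparable to }\cA,
\end{equation}
with equality at primes $p>k$. It follows that $\cA\cA\preceq\cA$ and $\bar\cA\preceq\cA$, and that $\cA_p$ is a ring for $p>k$. If $\nr I=g$, let $V(I)$ be the volume of the image of $\cA$ in $(\cO/I)_\Ad$.

\begin{lemma}\label{l:growth}
Let $\deg I=j\leq k$, and let $n\geq j+1$ be bounded. Then $I_n$ has codimension $2j$ in $\cO_n$, and $\det I_n\asymp Y(I)^{2(n-j-1)}W(I)$. If $j\geq1$ then $W(I)\asymp Y(I)^{2j+2}V(I)$.
\end{lemma}

\begin{proof}
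We may assume that $j\geq1$. By \eqref{eq:ball}, $\cO_n$ maps onto $\cO/I$. The determinant of $\xi_v^{-1}$ on $\cO/I$ is $(g(r_v)/c)^2$, where $c$ is the leading coefficient of $g$. The product formula gives $\prod_v|g(r_v)/c|_v\asymp Y(I)$. So the image of $\cB_n$ has volume $\asymp Y(I)^{2n}V(I)$, and this volume is $\asymp\det I_n$.
\end{proof}

For primitive $h\in\ZZ[t]$, \eqref{eq:norms} also gives
\begin{equation}\label{eq:scalar}
\det(hI)_n\asymp\|h\|_\infty^{\dim(hI)_n}\det I_{n-\deg h}.
\end{equation}

\begin{lemma}\label{l:link}
Let $I$ have norm $g$ and degree $j$, and let $\psi\in I$ be a non-zero integral element of bounded degree $n$. Then $I'=I\bar\psi/g$ is an ideal of degree $j'=2n-j$ containing $\bar\psi$. Its norm $g'$ satisfies $\nr\psi=\pm mgg'$ with $m\in\ZZ_{>0}$, and $I=I'\psi/g'$. Moreover,
\[
mY(I)Y(I')\ll\|\psi\|_\infty^2,\qquad
W(I')\ll\left(\frac{\|\psi\|_\infty}{Y(I)}\right)^{2j'+3}\det I_{n+1}.
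\]
\end{lemma}

\begin{proof}
All but the last assertion follow from $g\in I$, $I\bar I=g\cO$ and \eqref{eq:norms}. The map $\alpha\mapsto\alpha\bar\psi/g$ is an isomorphism from $I_{n+1}$ to $I'_{j'+1}$, a space of dimension $2j'+3$. By \eqref{eq:norms} it preserves integrality and has operator norm $O(\|\psi\|_\infty/Y(I))$.
\end{proof}

\subsection{From points to ideals}

We now deduce the bound $N(B)\ll B^{1+\ve}$ from Proposition \ref{p:ideals}. Let $x\in X(\QQ)$ have $H(x)\leq B$. Discarding at most six points, we may assume that $x\neq x_0$ and that $x$ lies on a smooth fibre. Then $t_0=\pi(x)\in\QQ$ and $y_3\neq0$. Put $Y_0=H(t_0)$.

In the Clifford algebra specialised at $t_0$, the element $\mathbf y=y_1e_1+y_2e_2+y_3e_3$ has square zero. Define
\[
I(x)=\{\alpha\in\cO:\alpha\mathbf y=0\}.
\]
Multiplication by an invertible central element identifies the odd part of the specialised algebra with $\cO/(t-t_0)\cong M_2(\QQ)$, and $\mathbf y$ becomes a non-zero nilpotent matrix. Thus $I(x)$ is an ideal of degree $1$ with $Y(I(x))=Y_0$, and it determines $x$. Modulo $t-t_0$ it is the plane spanned by the $e_i\mathbf y$, since $e\mathbf y=0$ for $e\in\bigoplus\QQ e_i$ only when $e$ is proportional to $\mathbf y$.

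We claim that
\begin{equation}\label{eq:Vx}
V(I(x))\ll H_S(x)/Y_0^2.
\end{equation}
Let $\lambda_v=\max(1,|t_0|_v)$, so that $\prod_v\lambda_v=Y_0$. The body $\cA$ is comparable to the unit ball for the norms $|\sum x_i\beta_i|_v=\max|x_i|_v\lambda_v^{d_i}$, so $\vol\cA\asymp Y_0^{-5}$. Put $|\mathbf y|_v=\max|y_i|_v\lambda_v^{w_i}$. Then $|e_i\mathbf y|_v\ll\lambda_v^{w_i}|\mathbf y|_v$ and $\prod_v|\mathbf y|_v=Y_0^{1/2}H_S(x)$.

Since $\sum y_ie_i\mathbf y=0$, there is a generator $\Xi$ of the second exterior power of our plane such that
\[
e_1\mathbf y\wedge e_2\mathbf y=y_3\Xi,\qquad e_2\mathbf y\wedge e_3\mathbf y=y_1\Xi,\qquad e_3\mathbf y\wedge e_1\mathbf y=y_2\Xi.
\]
Using the index at which $|\mathbf y|_v$ is attained, we get $|\Xi|_v\ll\lambda_v^{5/2}|\mathbf y|_v$. Here and above, the constants are $1$ at finite places. So $\cA$ meets the plane in a body of volume $\gg(Y_0^3H_S(x))^{-1}$, and \eqref{eq:Vx} follows from \eqref{eq:G3}.

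Take $k\geq3$ odd, $n=(k+1)/2$ and $Y=B^{1/(2k-1)}$. By \eqref{eq:heights}, \eqref{eq:Vx} and Lemma \ref{l:growth},
\[
\det I(x)_n\ll Y_0^{k-1/2}B^{1/2},\qquad\det I(x)_{n+1}\ll Y_0^{k+3/2}B^{1/2}.
\]
As $\dim I(x)_n=2k-1$, Minkowski's theorem gives a non-zero integral $\psi\in I(x)_n$ with $\|\psi\|_\infty^2\ll Y_0Y$. Multiplying by a power of $t$, we may assume that $\deg\psi=n$. Lemma \ref{l:link} now produces an ideal $I'(x)$ of degree $k$ with
\[
Y(I'(x))\ll Y,\qquad W(I'(x))\ll Y^{k+3/2}B^{1/2}=BY^2.
\]

The map $x\mapsto I'(x)$ is injective. Indeed, if $I'(x_1)=I'(x_2)$ then $I(x_2)=I(x_1)\gamma$ for some $\gamma\in\cO\otimes\QQ(t)$. Let $g_i$ be the norm of $I(x_i)$. Then $\alpha=g_1\gamma$ lies in $I(x_2)$ and $\nr\alpha$ is proportional to $g_1g_2$. Hence $\deg\alpha=1$, so $\alpha=a(t)+ce_1e_2$ with $c\in\QQ$. If $\mathbf y$ is the element attached to $x_2$, the coefficient of $e_1e_2e_3$ in $\alpha\mathbf y$ is $cy_3$. Therefore $c=0$. It follows that $a$, $g_1$ and $g_2$ are proportional, whence $\gamma\in\QQ^*$ and $x_1=x_2$.

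Proposition \ref{p:ideals} now gives
\[
N(B)\ll Y^{Ak^{2/3}}(BY^2)^{1+\ve}\ll B^{1+\ve+Ak^{-1/3}}.
\]
Since $A$ is independent of $k$, this proves Theorem \ref{t:main} for $\rho=1$.

\section{Counting ideals}\label{s:count}

Fix $k$. We call $\kappa\geq0$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\cN(Y,W)\ll Y^{\kappa+\ve}W^{1+\ve}
\end{equation}
for every $\ve>0$. We must find an admissible exponent $\kappa\leq Ak^{2/3}$. All ideals in this section have degree at most $k$.

\subsection{Reduction to irreducible norms}

Below, $h$ denotes a primitive irreducible polynomial of degree $e$.

\begin{lemma}\label{l:gap}
Let $I$ be an ideal and suppose that $h\nmid f$. The number of ideals $J\subset I$ with $\nr J=h\nr I$, $Y(J)\leq Y$ and $W(J)\leq W$ is $O(Y^\ve(1+W/W(I)))$.
\end{lemma}

\begin{proof}
We may assume that there is such a $J$. Put $n=\deg J+1$. The module $I/hI$ has length $2$, and each $J/hI$ is a simple submodule. For distinct $J,J'$ we therefore have $J_n\cap J_n'=(hI)_n$. Comparing dimensions by Lemma \ref{l:growth} gives $J_n+J_n'=I_n$. Both $(hI)_n$ and $I_n$ have covolume $\gg W(I)$, so the index in \eqref{eq:G4} satisfies
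\begin{equation}\label{eq:index}
\iota\ll(W/W(I))^2.
\end{equation}

Let $p$ be an odd prime dividing neither $\disc(h)\Res(h,f)$ nor the leading coefficient of $h\nr I$. Then $\mathfrak o=\ZZ_p[t]/(h)$ is a product of unramified discrete valuation rings, and the $p$-integral elements of $\cO$ modulo $h$ give $M_2(\mathfrak o)$. The $p$-integral elements of $I$ modulo $h$ give a module $\Lambda$ over this ring. It is torsion-free by Gauss's lemma, so $\Lambda\cong M_2(\mathfrak o)$. Division by $h\nr I$ shows that $I_n(\ZZ)\otimes\ZZ_p$ maps onto $\Lambda$.

Each $J$ defines a saturated submodule of $\Lambda$ of half its rank, that is, a point of $\PP^1(\mathfrak o)$. There are at most $(p+1)^e$ classes of such points modulo $p$. If $J,J'$ lie in the same class then $\iota\geq p^{2e}$. This contradicts \eqref{eq:index} once $p^e$ exceeds a large constant times $1+W/W(I)$. Only $O(\log2Y)$ primes were excluded, so we can choose such a prime with $p^e\ll Y^\ve(1+W/W(I))$.
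\end{proof}

\begin{lemma}\label{l:split}
Suppose that $h\mid\nr I$. Put $I^+=I+h\cO$ and $I^-=\{\alpha\in\cO:h\alpha\in I\}$. Then $\nr I=\nr I^+\nr I^-$ and $W(I)\gg W(I^+)W(I^-)$.
\end{lemma}

\begin{proof}
We have $I\cap h\cO=hI^-$, so $I^+/I\cong\cO/I^-$. This gives the first claim. Put $n=\deg I+1$.

If $I^+=h\cO$, then $I=hI^-$ and $\deg I\geq2e$. By \eqref{eq:scalar} and Lemma \ref{l:growth}, we have $W(I)\gg\|h\|_\infty^{2\deg I+3}W(I^-)$ and $W(h\cO)\asymp\|h\|_\infty^{4e+3}$. This suffices.

Otherwise $\nr I^+=h$ and $n-e=\deg I^-+1$. The spaces $I_n$ and $(h\cO)_n$ have intersection $(hI^-)_n$, and their sum is $I_n^+$ by a dimension count. Writing $j=\deg I^-$, we have
\[
\frac{\det(hI^-)_n}{\det(h\cO)_n}\asymp\|h\|_\infty^{-2j}W(I^-),\qquad\det I_n^+\asymp\|h\|_\infty^{2j}W(I^+).
\]
Now apply \eqref{eq:G4}.
\end{proof}

\begin{lemma}\label{l:irred}
If the bound \eqref{eq:adm} holds for the ideals with irreducible norm, then $\kappa$ is admissible. In particular $k+1$ is admissible.
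\end{lemma}

\begin{proof}
We use induction on the degree. Given $I\neq\cO$, choose $h\mid\nr I$. The ideal $I^-$ has smaller degree, so the possible $I^-$ obey \eqref{eq:adm}. So do the possible $I^+$. Indeed, these either have irreducible norm or equal $h\cO$, and there are $O(W)$ ideals $h\cO$ with $W(h\cO)\leq W$.

If $I^+=h\cO$ then $I=hI^-$. If $\nr I^+=h$ and $h\nmid\nr I^-$, then $I=I^+\cap I^-$. In these cases $I$ is determined by $(I^+,I^-)$, and we conclude by Lemma \ref{l:split} and a dyadic decomposition.

In the remaining case $\nr I^+=h$ divides $\nr I^-$. Then $h\nmid f$, since at a divisor of $f$ the local ideals are the powers of a maximal ideal whose square is generated by $h$. Given $I^-$, there are at most $k$ choices for $h$. By Lemmas \ref{l:gap} and \ref{l:split} there are then $O(Y^\ve W/W(I^-))$ choices for $I$. Summing over $I^-$ completes the induction.

For the last assertion, apply Lemma \ref{l:gap} with $I=\cO$ to each of the $O(Y^{k+1})$ polynomials $h\nmid f$. Each $h\mid f$ is the norm of just one ideal.
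\end{proof}

\subsection{Small values of the norm form}

Fix non-zero integral elements $u_0,\dots,u_3\in\cO$ which are mutually orthogonal for $\nr$. Put $a_i=\nr u_i$, and let $d\geq1$ be an upper bound for the degrees of the $u_i$. These data depend only on $X$.

\begin{lemma}\label{l:small}
For bounded $n$ and $0<\delta\leq1$ we have, uniformly in $v$,
\[
\vol\{\omega\in\cB_{n,v}:\|\nr\omega\|_v\leq\delta\}\ll\delta^{2n-2d}.
\]
\end{lemma}

\begin{proof}
We may assume that $n\geq d$, and that $\delta\in|\QQ_v^*|_v$. For a linear form $z$ on the polynomials of degree at most $2n$, put $G(z)=\int\phi(\omega)e_v(z(\nr\omega))\,d\omega$. By orthogonality of characters, or by the Fej\'er kernel if $v=\infty$, the volume is
\[
\ll\delta^{2n+1}\int_{\|z\|\leq1/\delta}|G(z)|\,dz.
\]
On the elements $t^ru_i$ with $0\leq r\leq n-d$, the Gram matrix of $z\circ\nr$ is block diagonal, with Hankel blocks $M_i=(z(a_it^{r+s}))_{r,s}$. Hence \eqref{eq:gauss} gives
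\begin{equation}\label{eq:blocks}
G(z)\ll\prod_{i=0}^3\cH(M_i)^{-1/2}\leq\sum_{i=0}^3\cH(M_i)^{-2}.
\end{equation}
The $2(n-d)+1$ distinct entries of $M_i$ are fixed independent linear forms in $z$, which we complete to a system of coordinates using $2d$ more. We have $\cH(M_i)\ll\delta^{-n}$ on the domain of integration. Lemma \ref{l:hankel} with $\eta=1/n$ therefore bounds the integral by $O(\delta^{-2d-1})$.
\end{proof}

\subsection{Ideals in a given class}

The next result deals with ideals whose covolume is small in terms of their norm. Note that it reduces the exponent $\kappa$ to $(1-\theta)\kappa$.

\begin{proposition}\label{p:class}
Let $\kappa$ be admissible, $1\leq j\leq k$ and $0<\theta\leq1$. Suppose that $Y\geq1$ and $1\leq W\leq Y^{2j-1-\theta k}$. Then the number of ideals of degree $j$ with $Y\leq Y(I)<2Y$ and $W(I)\leq W$ is $O(Y^{A+(1-\theta)\kappa}W)$.
\end{proposition}

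\begin{proof}
Put $Z=CY^{1-\theta/2}$ for a large constant $C$, so that $Z^{2j-1}\geq CW$. For $I$ as in the statement, let $\nu(I)$ be the number of integral elements of $I_j$ with $\|\cdot\|_\infty\leq Z$. By \eqref{eq:G1}, the space $I_{j+1}$ has $\gg Z^{2j+3}/W$ integral elements of size at most $Z/2$. These take $O(Z^4)$ values modulo $\cO_j$, so $\nu(I)>1$. Multiplying by powers of $t$, we see that $\gg\nu(I)$ of the elements counted by $\nu(I)$ have degree exactly $j$.

Write such an element as $\bar\psi$. Lemma \ref{l:link} attaches to it the ideal $I'=I\psi/g$ of degree $j$, which contains $\psi$, and an integer $m$. With $Y'=Y(I')$ we have
\begin{equation}\label{eq:ranges}
mYY'\asymp\|\nr\psi\|_\infty\ll Z^2,\qquad m\ll Y,\qquad Y'\ll Y^{1-\theta},\qquad W(I')\ll W.
\end{equation}
The pair $(I',\psi)$ determines $I$, so we may write $\nu(\psi)$ for $\nu(I)$. Let $\Psi(I',m)$ be the set of $\psi$ which arise with given $I'$ and $m$. The number of ideals $I$ is then
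\[
\ll\sum_{I'}\sum_m\sum_{\psi\in\Psi(I',m)}\frac1{\nu(\psi)}.
\]
We shall prove that
\begin{equation}\label{eq:inner}
\sum_{\psi\in\Psi(I',m)}\frac1{\nu(\psi)}\ll\frac{Y^AW}{W(I')}.
\end{equation}
This suffices, since \eqref{eq:adm} and \eqref{eq:ranges} give $\sum_{I'}1/W(I')\ll Y^{1+(1-\theta)\kappa}$.

Fix $I'$ and $m$, and put $n=j+1$. For $\psi\in\Psi(I',m)$ define a body $M(\psi)$ in $\cO_n$ by
\[
M_v(\psi)=\{\alpha:\|\alpha\bar\psi\|_v\leq\|\nr\psi\|_v\}.
\]
It contains $\psi$. By \eqref{eq:norms}, its elements satisfy $\|\alpha\|_v\ll\|\psi\|_v$ and $\|\nr\alpha\|_v\ll\|\nr\psi\|_v$, with constants $1$ at finite places. For $p\nmid m$, $M_p(\psi)$ is the unit ball.

The isomorphism $\Phi:I'\to I$ given by $\alpha\mapsto\alpha\bar\psi g/\nr\psi$ preserves degrees. By \eqref{eq:norms}, it takes $M(\psi)\cap(I_n')_\Ad$ to a body which is the unit ball at every finite place and is comparable to the ball of radius $Y$ at infinity. This body has volume $\gg Y^{2j+3}/W$. Moreover, $M(\psi)$ contains the balls of radius $|m|_p$ at each $p$ and of radius $\gg mYY'/Z$ at infinity. Its image modulo $I_n'$ therefore has volume $\gg(YY'/Z)^{2j}W(I')$. By \eqref{eq:G3},
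\begin{equation}\label{eq:volM}
\vol M(\psi)\gg\frac{Y^{2j+3}}{W}\left(\frac{YY'}{Z}\right)^{2j}W(I').
\end{equation}

Let $M^\circ(\psi)$ be the set of $\omega\in M(\psi)$ such that $\|\nr\omega\|_p=\|\nr\psi\|_p$ for all $p\mid m$ and $\|\nr\omega\|_\infty\geq c\|\nr\psi\|_\infty$, where $c>0$ is a small constant. At each of these places, some coefficient of $\nr$ is a quadratic form whose supremum on $M_v(\psi)$ is essentially attained at $\psi$. A non-zero quadratic form over $\mathbb F_p$ is non-zero on at least a quarter of all vectors. Similarly, a real quadratic form is comparable to its supremum on a proportion $\gg1$ of any convex body. Hence $\vol M^\circ(\psi)\gg Y^{-1}\vol M(\psi)$.

All the sets $M^\circ(\psi)$ lie in the set $\Omega$ of those $\omega\in(\cO_n)_\Ad$ for which
\[
\|\omega\|_p\leq1,\qquad\|\nr\omega\|_p\leq|m|_p,\qquad\|\omega\|_\infty\ll Z,\qquad\|\nr\omega\|_\infty\ll mYY'.
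\]
Applying Lemma \ref{l:small} at infinity and at each $p\mid m$, and using $Z^2\ll Y^2$, we obtain
\begin{equation}\label{eq:volOmega}
\vol\Omega\ll m^\ve Z^{4n-1}\left(\frac{YY'}{Z^2}\right)^{2n-2d}\ll\frac{Y^A(YY')^{2j+2}}{Z}.
\end{equation}

Suppose that $\omega\in M^\circ(\psi)\cap M^\circ(\psi_1)$. The identity
\[
(\psi_1\bar\omega)(\omega\bar\psi)=(\nr\omega)\,\psi_1\bar\psi,
\]
used at the places dividing $m\infty$, shows that $\psi_1\in\lambda M(\psi)$ with $\lambda=O(1)$. Thus $\Phi(\psi_1)$ is an integral element of $I_j$ of size $O(Y)$. As $\dim I_j\leq2j+3$, the number of such $\psi_1$ is $O((Y/Z)^{2j+3}\nu(\psi))$, by \eqref{eq:G1}. This holds for every $\psi$ with $\omega\in M^\circ(\psi)$, so
\[
\sum_{\psi:\ \omega\in M^\circ(\psi)}\frac1{\nu(\psi)}\ll(Y/Z)^{2j+3}.
\]
Integrate over $\omega\in\Omega$ and insert \eqref{eq:volM} and \eqref{eq:volOmega}. The left side of \eqref{eq:inner} is then
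\[
\ll\frac{Y^A(YY')^2}{Z^4}\cdot\frac{W}{W(I')},
\]
which proves \eqref{eq:inner} since $YY'\ll Z^2$.
\end{proof}

\subsection{Ideals with a given norm}

We turn to the opposite range, in which the covolume is large.

\begin{proposition}\label{p:norm}
Let $g\nmid fa_0a_1a_2a_3$ be primitive and irreducible of degree $j\leq k$, and put $Y=\|g\|_\infty$. For every $R>0$,
\[
\#\{I:\nr I=g,\ V(I)\leq R\}\ll Y^{j+A}R+Y\sum_{\substack{\nr I=g\\V(I)\ll1/R}}\frac1{V(I)}.
\]
\end{proposition}

\begin{proof}
Let $K=\QQ[t]/(g)$. We may assume that $g$ is the norm of an ideal, so that $\cO/g\cO\cong\End_K(E)$ with $E=K^2$. The ideals of norm $g$ are the annihilators of the lines $Ks\subset E$. If $I$ annihilates $s\neq0$, then $V(I)$ is equal to $V(s)=\vol(\cA s)$.

Call an odd prime $p>k$ \emph{good} if $p\nmid\disc(g)\Res(g,f)$, and call all other places \emph{bad}. A bounded factor at each bad place contributes $O(Y^\ve)$ in total. At a good prime, $R_p$ is the maximal order of $K_p=K\otimes\QQ_p$ and $\cA_p\cong M_2(R_p)$.

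For almost all $\sigma\in E_\Ad$ the set $\cA\sigma$ is a body, whose volume we denote by $V(\sigma)=\prod_vV_v(\sigma_v)$. We have $V(\lambda\sigma)=|\lambda|^2V(\sigma)$ for ideles $\lambda$ of $K$. For a suitably large constant $C$, put
\[
\Sigma=\{\sigma\in E_\Ad:R/C\leq V(\sigma)\leq CR\}.
\]

\emph{Step 1: a lower bound.} Let $s\neq0$ satisfy $V(s)\leq R$. We construct many $\sigma\in\Sigma$ for which $s$ lies in a fixed enlargement of $\cA\sigma$.

For $p>k$, take $\sigma_p$ to be any generator of the $\cA_p$-module $\cA_ps$. The generators form a proportion at least $(1-p^{-2})^j$ of this module if $p$ is good. For other $p>k$ they form a proportion at least $2^{-4j}$, since the units of $\cA_p$ do. At the remaining places take $\sigma_v=\lambda_v(1+\alpha)s$, where $\lambda_p=1$ and $\lambda_\infty=(R/V(s))^{1/(2j)}$. Here $\alpha$ runs over a small fixed multiple of $\cA_v$, so that $(1+\alpha)^{-1}$ lies in a bounded multiple of $\cA_v$.

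These $\sigma$ lie in $\Sigma$ and form a set of volume $\gg RY^{-\ve}$. Unfolding the action of $K^*$, and using \eqref{eq:G1} to remove the enlargement, we find that
\begin{equation}\label{eq:lower}
RY^{-\ve}\,\#\{I:\nr I=g,\ V(I)\leq R\}\ll\int_{\Sigma/K^*}\#(\cA\sigma)\,d\sigma.
\end{equation}

\emph{Step 2: duality.} Equip $E$ with the pairing $\langle s,s'\rangle=\Tr_{K/\QQ}\det(s,s')$, which satisfies $\langle\alpha s,s'\rangle=\langle s,\bar\alpha s'\rangle$. By \eqref{eq:G2}, the integrand in \eqref{eq:lower} is $\ll R\cdot\#(\cA\sigma)^*$.

Suppose that $0\neq s'\in(\cA\sigma)^*$. Since $\bar\cA\cA\preceq\cA$, we have $\cA s'\preceq(\cA\sigma)^*$, and so $V(s')\ll1/R$. Furthermore, $\sigma$ lies in a fixed enlargement of $(\cA s')^*$, which has volume $\asymp1/V(s')$. Separating the term $s'=0$ and unfolding again, we get
\[
\#\{I:\nr I=g,\ V(I)\leq R\}\ll Y^\ve\Bigg(\vol(\Sigma/K^*)+\sum_{\substack{\nr I=g\\V(I)\ll1/R}}\frac1{V(I)}\Bigg).
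\]
It remains to show that $\vol(\Sigma/K^*)\ll Y^{j+A}R$.

\emph{Step 3: local densities.} Normalise the measure on $K_v=K\otimes\QQ_v$ by the basis $1,t,\dots,t^{j-1}$, and use product measures on $E_v$ and $\End(E_v)$. We fibre $E_\Ad$ over $\PP^1(\Ad_K)$ and apply Tate's formula for the volume of the norm one idele class group. This yields
\[
\vol(\Sigma/K^*)\ll R\cdot\Res_{s=1}\zeta_K(s)\cdot\mu_\infty\prod_p\frac{\mu_p}{\zeta_{K,p}(1)},\qquad
\mu_v=\int_{K_v}\frac{dx}{V_v(1,x)},
\]
where $\zeta_{K,p}$ is the Euler factor above $p$. The residue is $O(Y^\ve)$, by Landau's bound $O((\log2|\disc K|)^{j-1})$.

Up to a null set, the cone $\nr=0$ in $\End(E_v)$ consists of the matrices
\[
\begin{pmatrix}-xb&b\\-xc&c\end{pmatrix},
\]
and its Leray measure is $dx\,db\,dc$. For fixed $x$ these matrices form the annihilator of $(1,x)$. By the local form of \eqref{eq:G3}, the part of the cone in $\cA_v$ has measure $\asymp\mu_v\vol\cA_v$, with equality at finite places.

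Let $\varrho_v$ be the Leray measure of this part when the Haar measures are rescaled to give $\cA_v$ and $R_v$ volume $1$. Then $\mu_v\asymp\varrho_v/\vol R_v$, again with equality at finite places. As in Lemma \ref{l:growth}, we have $\prod_v\vol R_v\asymp Y^{1-j}$. At a good prime
\[
\varrho_p=\prod_{\mathfrak p\mid p}\left(1+\frac1{N\mathfrak p}\right)\leq\zeta_{K,p}(1).
\]
So it is enough to prove that $\prod_{v\text{ bad}}\varrho_v\ll Y^A$.

\emph{Step 4: the bad places.} Write $\xi=\xi_v$. Give the $\QQ_v$-linear forms $z$ on $K_v$ the coordinates $z(\xi^r)$ for $0\leq r<j$, and put $M(z)=(z(\xi^{r+s}))_{0\leq r,s<j}$. Let
\[
G(z)=\int\phi(\alpha)e_v(z(\nr\alpha))\,d\alpha,
\]
taken in the coordinates which define $\cA_v$. Fourier inversion and Fatou's lemma give $\varrho_v\ll\int|G(z)|\,dz$.

The elements $\xi^{r+d}u_i$ with $0\leq r<j$ lie in a bounded multiple of $\cA_v$. Hence \eqref{eq:blocks} holds with $M_i=M(z(b_i\,\cdot))$, where $b_i=\xi^{2d}a_i\in K^*$. Changing variables, we obtain
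\[
\varrho_v\ll\max_i|N_{K/\QQ}b_i|_v^{-1}\int\cH(M(z))^{-2}\,dz.
\]
Now $N_{K/\QQ}b_i=n_i/g(r_v)^{2d}$, where $n_i$ is a non-zero integer of size $O(Y^{2d})$ which does not depend on $v$ apart from its sign. The product of the maxima over the bad places is therefore $O(Y^A)$.

To bound the integral, let $\Delta_v=\disc(g)/g(r_v)^{2j-2}$. Write $z=\Tr(x\,\cdot)$, where $x\in K_v$ has conjugates $x_1,\dots,x_j$. Then $M(z)=P^T\mathrm{diag}(x_i)P$, where $P$ is the Vandermonde matrix of the conjugates of $\xi$. Its entries are bounded and $(\det P)^2=\Delta_v$. Hence
\[
\prod_i\max(1,|x_i|_v)\ll|\Delta_v|_v^{-j}\cH(M(z)).
\]
The set on which all $|x_i|_v\leq1$ has bounded measure in the coordinates $z$. It follows that $\int\cH(M(z))^{-3/2}\,dz\ll|\Delta_v|_v^{-3j/2}$. Interpolating between this and Lemma \ref{l:hankel} by H\"older's inequality gives
\[
\int\cH(M(z))^{-2}\,dz\ll|\Delta_v|_v^{-\ve}
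\]
for every $\ve>0$. Since $\prod_{v\text{ bad}}|\Delta_v|_v^{-1}\ll Y^{4j}$, taking $\ve=1/k$ completes the proof.
\end{proof}

\subsection{Completion of the proof}

We can now prove Proposition \ref{p:ideals}. By Lemma \ref{l:irred} there are admissible exponents. Their infimum $\kappa$ is itself admissible. Put $\theta=k^{-2/3}$ and $\theta'=k^{-1/3}$.

Let $\cN_j(Y,W)$ be the number of ideals with irreducible norm of degree $j\leq k$, such that $Y\leq Y(I)<2Y$ and $W(I)\leq W$. For bounded $Y$ this is $O(W^{1+\ve})$. So we may assume that $Y$ is large, and in particular that none of the norms divides $fa_0a_1a_2a_3$.

If $W\leq Y^{2j-1-\theta k}$, then Proposition \ref{p:class} gives
\begin{equation}\label{eq:first}
\cN_j(Y,W)\ll Y^{A+(1-\theta)\kappa}W.
\end{equation}

Next suppose that $W\geq W_1=Y^{2j+6+\theta'k}$. Apply Proposition \ref{p:norm} with $R\asymp W/Y^{2j+2}$ to each of the $O(Y^{j+1})$ possible norms. By Lemma \ref{l:growth},
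\[
\cN_j(Y,W)\ll Y^AW+Y^{2j+3}\sum_I\frac1{W(I)}.
\]
The sum runs over ideals of degree $j$ with $Y\leq Y(I)<2Y$ and $W(I)\ll Y^{4j+4}/W$. These satisfy $W(I)\leq Y^{2j-1-\theta'k}$. We may therefore apply Proposition \ref{p:class} with $\theta'$ in dyadic ranges, to get
\[
\cN_j(Y,W)\ll Y^AW+Y^{2j+A+(1-\theta')\kappa}.
\]

For any $W>Y^{2j-1-\theta k}$ we use this with $\max(W,W_1)$ in place of $W$. The result is
\begin{equation}\label{eq:second}
\cN_j(Y,W)\ll\left(Y^{A+(\theta+\theta')k}+Y^{A+\theta k+(1-\theta')\kappa}\right)W.
\end{equation}

By \eqref{eq:first}, \eqref{eq:second}, Lemma \ref{l:irred} and the minimality of $\kappa$,
\[
\kappa\leq A+\max\left\{(1-k^{-2/3})\kappa,\ \ 2k^{2/3},\ \ k^{1/3}+(1-k^{-1/3})\kappa\right\}.
\]
Whichever term is largest, it follows that $\kappa\leq(A+2)k^{2/3}$. This proves Proposition \ref{p:ideals}.

\section{Surfaces of larger Picard rank}\label{s:two}

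It remains to prove Theorem \ref{t:two}, which also supplies the outstanding cases of Theorem \ref{t:main}.

\subsection{Contractions}

We refer to \cite{KST} for the geometry of $X$. Over $\bar\QQ$ there are ten conic classes, in five pairs $C_i,C_i'$ with $C_i+C_i'=-K_X$. The differences $C_i-C_i'$ span the orthogonal complement of $K_X$ over $\QQ$. The Galois group acts on them by signed permutations with an even number of sign changes.

Since $\rho\geq2$, some Galois orbit $\{C_1,\dots,C_n\}$ contains no complementary pair. Choose $n$ minimal. The parity condition rules out $n=4$. If $n=1$, then $X$ contains a conic over $\QQ$ and \eqref{eq:BS} applies. So assume that $n\in\{2,3,5\}$, and let $F$ be the field of definition of $C_1$, which has degree $n$.

Then $X$ is the blow-up of a del Pezzo surface $X_0$ of Picard rank $1$ in a reduced finite subscheme $P$, which has $\rho-1$ closed points. The three cases are as follows.
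\begin{itemize}
\item If $n=2$, then $X_0=\mathrm R_{F/\QQ}\PP^1$ and $-K_{X_0}$ pulls back to $2(C_1+C_2)$.
\item If $n=3$, then $X_0$ has degree $6$ and $-K_{X_0}$ pulls back to $C_1+C_2+C_3$. Its two triples of skew lines are conjugate over a quadratic field $F'$, since otherwise $n$ would not be minimal.
\item If $n=5$, then $X$ is the blow-up of $\PP^2$ in a closed point with residue field $F$. Contracting the conic through this point gives a surface $X_0$ of degree $5$.
\end{itemize}

Let $G\subset\PGL_2$ be, respectively, the trivial group, the torus $\mathrm R_{F'/\QQ}\mathbb G_m/\mathbb G_m$ and $\PGL_2$. It has dimension $n-2$ and acts on $\mathrm R_{F/\QQ}\PP^1$, a form of $(\PP^1)^n$. Let $\cP$ be the stable locus. This is the whole space if $n=2$. If $n=3$, it is the set where no two coordinates equal the same fixed point of $G$. If $n=5$, it is the set where no three coordinates coincide.

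In each case there is a $G$-torsor $\cP\to X_0$. For $n=5$ see \cite[\S3.1]{Sko}. For $n=3$, the quotient $\cP/G$ is a sextic del Pezzo surface with invariants $F,F'$. Such a surface with a rational point is determined by these invariants \cite{Blunk}.

Every point of $X_0$ over $\QQ$ or $\QQ_v$ lifts to $\cP$. Indeed, for odd $n$, the twist of $\PP^1$ by the fibre is a conic with a point of odd degree. The class of the fibre is therefore trivial in $H^1(\cdot,\PGL_2)$, into which $H^1(\cdot,G)$ injects.

\subsection{A spacing argument}

Fix a projective embedding of $X_0$, and hence $v$-adic distances on it. For $x\in U(\QQ)$, let $m_v(x)\geq1$ be the reciprocal of the distance from $x$ to $P(\QQ_v)$. We take this to be $1$ if $P(\QQ_v)$ is empty or at distance at least $1$, and we round down to a power of $2$ if $v=\infty$. The product $m(x)=\prod_vm_v(x)$ is a height attached to the exceptional divisor. If $H_0$ is an anticanonical height on $X_0$, then
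\[
H(x)\asymp H_0(x)/m(x).
\]

A \emph{modulus} $\fm$ is a choice of such numbers $m_v$, almost all equal to $1$, and of a point $P_v\in P(\QQ_v)$ whenever $m_v>1$. Put $m=\prod m_v$ and $\vartheta(\fm)=\prod_{m_p>1}(1+1/p)$. Comparison with the Dedekind zeta functions of the closed points of $P$ gives
\begin{equation}\label{eq:moduli}
\sum_{m\leq M}\vartheta(\fm)\ll M(\log2M)^{\rho-2}.
\end{equation}

\begin{lemma}\label{l:spacing}
The number of $x\in X_0(\QQ)$ with $H_0(x)\leq\Lambda$ which lie within $1/m_v$ of $P_v$ whenever $m_v>1$ is
\[
\ll\vartheta(\fm)\left(m^{n-2}+\Lambda/m^2\right).
\]
\end{lemma}

\begin{proof}
Choose compact neighbourhoods $G_v^0$ of the identity in $G(\QQ_v)$, and compact sets $\Omega_v\subset\cP(\QQ_v)$ mapping onto $X_0(\QQ_v)$. For almost all $p$ we can take $G(\ZZ_p)$ and $\cP(\ZZ_p)$, by Lang's theorem. Let $\Omega_\fm$ be the part of $\prod_vG_v^0\Omega_v$ lying above the given neighbourhoods of the $P_v$.

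The fibres have dimension $n-2$, and $\#G(\ZZ/m_p\ZZ)\leq m_p^{n-2}(1+1/p)$ for almost all $p$. Hence $\Omega_\fm$ is covered by $O(\vartheta(\fm)m^{n-2})$ products of balls of radius $1/m_v$ in $\PP^1(F\otimes\QQ_v)$.

For $\gamma\in G(\Ad)$ and $\zeta\in\PP^1(F)$, put
\[
H_\gamma(\zeta)=\prod_w\|\gamma_w\zeta\|_w\,|\det\gamma_w|_w^{-1/2}.
\]
Here $w$ runs over the places of $F$, normalised so that the product formula holds. The anticanonical bundle of $X_0$ pulls back equivariantly to that of $\cP$. So if $\zeta$ lies above $x$ and $\gamma\zeta\in\Omega_\fm$, then $H_\gamma(\zeta)^2\asymp H_0(x)$.

If $\zeta\neq\zeta'$ both have $H_\gamma^2\ll\Lambda$, the product formula shows that the product over $w$ of the normalised chordal distances between $\gamma\zeta$ and $\gamma\zeta'$ is $\gg1/\Lambda$. Subdividing the archimedean ball, we see that each of our products of balls contains $O(1+\Lambda/m^n)$ such points $\gamma\zeta$.

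Thus, uniformly in $\gamma$, there are $O(\vartheta(\fm)(m^{n-2}+\Lambda/m^2))$ points $\zeta\in\cP(\QQ)$ with $\gamma\zeta\in\Omega_\fm$ whose image has height at most $\Lambda$. Integrate this over $G(\Ad)/G(\QQ)$, which has finite volume. Each $x$ in the statement contributes at least $\vol\prod G_v^0\gg1$.
\end{proof}

By Lemma \ref{l:spacing} and \eqref{eq:moduli}, the points with $m(x)\ll H(x)^{1/(n-1)}$ contribute
\begin{equation}\label{eq:side}
\ll\sum_{m\ll B^{1/(n-1)}}\vartheta(\fm)\left(m^{n-2}+\frac Bm\right)\ll B(\log B)^{\rho-1}
\end{equation}
to $N(B)$.

If $n\in\{2,3\}$, the orbit $\{C_1',\dots,C_n'\}$ gives a second contraction of the same kind. The two exceptional divisors add up to $-2K_X/(n-1)$. Hence every point satisfies $m(x)\ll H(x)^{1/(n-1)}$ for one of the two contractions, and Theorem \ref{t:two} follows in these cases.

\subsection{The remaining range}

Suppose finally that $n=5$, so that $\rho=2$. Let $T(x)$ be the height of the image of $x$ in $\PP^2$. Since $H(x)\asymp T(x)m(x)$, in view of \eqref{eq:side} it suffices to count the points with $T(x)\ll H(x)^{3/4}$.

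The conic through the centre of the blow-up $X\to\PP^2$ has a point of degree $5$, so it is isomorphic to $\PP^1$. We may therefore take the centre to be $(1:\tau:\tau^2)$, where $F=\QQ(\tau)$ and $\tau$ is integral, with minimal polynomial $\varphi$. From now on we define $m_v$ and $P_v$ with respect to this centre. Writing $m=m_0m_\infty$, we have $H(x)\asymp T(x)^3/m$.

Consider the linear map
\[
L:F\to\QQ^3,\qquad L(w)=\left(\Tr_{F/\QQ}\frac{w\tau^i}{\varphi'(\tau)}\right)_{0\leq i\leq2}.
\]
It sends $\ZZ[\tau]$ onto $\ZZ^3$, and its kernel is $\QQ+\QQ\tau$. Each $P_v$ corresponds to a factor $\QQ_v$ of $F\otimes\QQ_v$. The idempotent $\iota_v$ of this factor is mapped to a vector representing $P_v$, which is primitive for almost all $v$.

Let $\mathbf x\in\ZZ^3$ be a primitive vector representing $x$. Apart from bounded denominators at finitely many primes, $\mathbf x/m_0$ belongs to $L(\ZZ_p[\tau]+m_p^{-1}\ZZ_p\iota_p)$ for every $p$. By strong approximation in the kernel of $L$, there is $w\in F$ with $L(w)=\mathbf x/m_0$ whose denominator ideal has norm $O(m_0)$. This element determines $x$, and it can be translated freely by $\ZZ+\ZZ\tau$.

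Fix $m_\infty$ and $P_\infty$, and restrict to dyadic ranges $T(x)\asymp T$ and $m\asymp M$. At infinity, $\mathbf x$ is within $O(T/m_\infty)$ of a multiple of $L(\iota_\infty)$. Hence $w$ lies in $u+u'\tau+\mathscr R$ for some $(u,u')\in\RR^2$, where $\mathscr R\subset F\otimes\RR$ is a box with one side $O(Tm_\infty/M)$ and four sides $O(T/M)$. After enlarging $\mathscr R$ by a constant factor, this holds for a set of $(u,u')$ of measure $\gg(T/M)^2$.

Two distinct elements with denominators of norm $O(M/m_\infty)$ have a difference of norm $\gg(m_\infty/M)^2$. So any translate of $\mathscr R$ contains $O(1+T^5/(M^3m_\infty))$ such elements. Integrating over $(u,u')\in[0,1]^2$, we find that the number of points $x$ is
\[
\ll\frac{M^2}{T^2}+\frac{T^3}{Mm_\infty}=\frac{T^4}{B'^2}+\frac{B'}{m_\infty},\qquad\text{where }B'=\frac{T^3}{M}\ll B.
\]
We sum this over dyadic $B'\ll B$ and $T\ll B'^{3/4}$, and over the $O(\log B)$ possible values of $m_\infty$. The total is $O(B\log B)$. This completes the proof of Theorem \ref{t:two}, and so also of Theorem \ref{t:main}.

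\end{document}
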